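\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\wO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Selection of bar states and dipoles]{Selection of bar states and dipoles on the torus at high Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
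We show how the two-dimensional Navier--Stokes equations choose between a bar state (Kolmogorov flow) and a dipole, for data in sets that do not shrink with the viscosity $\nu$. On the square torus we treat arbitrary $L^2$ perturbations of the bar vorticity of small size $\eps$. Uniformly as $\nu\to0$, the relative amplitude $A$ of the transverse mode stays $O(\eps^{2/3})$ for all time, and $A^{3/2}$ plus an explicit linear functional of the vorticity is an adiabatic invariant. This gives a formula for the final state, and both outcomes occur on open sets of data. The exponent $2/3$ is attained. The transition towards a dipole is already triggered by trigonometric polynomials of size $\nu^\beta$ for every $\beta<1$, whereas the threshold on non-square tori is $\nu^{1/3}$. On nearly square tori we derive, for large data, a closed ordinary differential equation for the distribution of energy between the lowest modes. It turns a dipole into a bar state in finite rescaled time.
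\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Simulations of two-dimensional turbulence in a periodic box typically end in one of two coherent structures \cite{YMC,BS}. One is a pair of opposite jets, called a bar state or Kolmogorov flow. The other is a pair of opposite vortices, called a dipole. We study the choice between them for the Navier--Stokes equations
\begin{equation}\label{NS}
\pa_t\Om+U\cdot\nabla\Om=\nu\Delta\Om,\qquad U=(-\pa_y,\pa_x)\Delta^{-1}\Om,\qquad \Om|_{t=0}=\Om_0,
\end{equation}
on $\T_{2\pi\kappa}\times\T_{2\pi}$, where $\Om_0\in L^2$ has mean zero and $0<\nu\ll1$.

When $\kappa<1$, the bar state $\e^{-\nu t}\cos y$ and its translates are the slowest decaying solutions. Chen, Jia, Wei and Zhang \cite{CJWZ} proved that they are asymptotically stable under $H^3$ perturbations of size $\ll\nu^{1/3}$. When $\kappa=1$, which is the case where dipoles are observed, the lowest eigenspace is
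\[
\E=\operatorname{span}\{\cos x,\sin x,\cos y,\sin y\},
\]
and $\e^{-\nu t}w$ solves \eqref{NS} for every $w\in\E$. Decay rates therefore do not distinguish the bar state $\cos y$ from the dipoles $A\cos x+\cos y$. The choice is made by the nonlinear dynamics over times of order $1/\nu$.

\subsection{Statement of the main results}

Let first $\kappa=1$. After a translation and a rescaling of amplitude and time, any datum near a bar state has the form
\begin{equation}\label{data}
\Om_0=\cos y+A_0\cos x+f_0,\qquad A_0\ge0,\quad f_0\perp\E .
\end{equation}
In terms of the slow time $\tau=\nu t$, set
\[
A(\tau)=\frac{\e^{\tau}}{2\pi^2}\Big|\int\Om(\tau/\nu)\,\e^{-\ii x}\,dxdy\Big|,\qquad h_n=\frac1{2\pi^2}\int f_0\cos ny\,dxdy,
\]
\[
L(\tau)=\sum_{n\ge3,\ n\ \mathrm{odd}}\frac{h_n}{n}\big(1-\e^{-(n^2-1)\tau}\big).
\]
We also need a universal constant. With $W=\cos x-Y^2/2$ on $\T_{2\pi}\times\R$, let
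\begin{equation}\label{const}
\begin{gathered}
\Gamma(\sigma)=\int_{\{W>\sigma\}}dxdY,\qquad M(\sigma)=\int_{\{W>\sigma\}}\cos x\,dxdY,\\
\K=\int_{-\infty}^1\frac{M^2}{\Gamma}\,d\sigma\in(0,\infty),\qquad c_*=\frac{3\pi^2}{2\K}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm1}
There are absolute constants $C,\eps_0>0$, $\gamma\in(0,\frac1{100}]$ and $N\ge2$ with the following property. Let $\eps\le\eps_0$ and $0<\nu\le\eps^N$, and let $\Om_0$ be given by \eqref{data} with $\|f_0\|_{L^2}\le\eps$ and $A_0\le\eps^{2/3}$. Then $\e^{\nu t}\Om(t)$ converges in $L^2$ to an element of $\E$ as $t\to\infty$, and
\begin{equation}\label{stab}
\sup_{t\ge0}\ \inf_{y_0}\|\e^{\nu t}\Om(t)-\cos(y-y_0)\|_{L^2}\le C\eps^{2/3}.
\end{equation}
On every interval $[\tau_1,\tau_2]\subset[0,\infty]$ where $A^{3/2}\ge\eps^{1+\gamma}$,
\begin{equation}\label{law}
\big|A(\tau_2)^{3/2}-A(\tau_1)^{3/2}-c_*\big(L(\tau_2)-L(\tau_1)\big)\big|\le\eps^{1+2\gamma}.
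\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions,
\begin{equation}\label{upper}
A(\infty)^{3/2}\le\max\Big\{A_0^{3/2}+c_*L(\infty),\ c_*\sup_{\tau\ge0}\big(L(\infty)-L(\tau)\big)\Big\}+2\eps^{1+\gamma}.
\end{equation}
If $A_0^{3/2}+c_*L(\tau)\ge2\eps^{1+\gamma}$ for all $\tau$, then
\begin{equation}\label{final}
\big|A(\infty)^{3/2}-A_0^{3/2}-c_*L(\infty)\big|\le\eps^{1+2\gamma}.
\end{equation}
\end{corollary}

For example, suppose that $h_n=0$ for odd $n\ge5$, the rest of $f_0$ being arbitrary. If $h_3\le0$ or $A_0^{3/2}\ge2\eps^{1+\gamma}$, the corollary gives
\[
A(\infty)^{3/2}=\big(A_0^{3/2}+\tfrac13c_*h_3\big)_++O(\eps^{1+\gamma}).
\]
A peaked vorticity profile ($h_3>0$) thus produces a dipole component. A flattened one ($h_3<0$) reduces such a component, and removes it to leading order if $|h_3|$ is large enough. The next theorem shows that the dipole also emerges from a much smaller seed.

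\begin{theorem}\label{thm2}
There is an absolute constant $c_0>0$ such that the following holds. Fix $k_0\ge1$, and let $\eps$ be small depending on $k_0$. Suppose that
\begin{equation}\label{seed}
\Om_0=\cos y+A_0\cos x+\eps\cos3y+r_0,\qquad r_0\perp\E,\quad\|r_0\|_{L^2}\le c_0\sqrt\eps\,A_0,
\end{equation}
with $\eps^{k_0}\le A_0\le\eps$.
\begin{itemize}
\item[(i)] There is $c=c(k_0)>0$ such that $\nu\le c\,\eps/|\log\eps|$ implies
\[
\max_{\tau\le1}A(\tau)\ge c\,(\eps/|\log\eps|)^{2/3}.
\]
\item[(ii)] If $\nu\le\eps^N$, then uniformly for $0\le\tau\le\infty$,
\[
A(\tau)^{3/2}=\tfrac13c_*\eps\,(1-\e^{-8\tau})+O(k_0\eps^{1+\gamma}|\log\eps|).
\]
\end{itemize}
\end{theorem}

We turn to nearly square tori, $\kappa^{-2}=1+\delta$ with $\delta>0$ small. Let $q(t)$ be the fraction of the kinetic energy carried by the modes $\e^{\pm\ii x/\kappa}$. For $0<q<1$, put $w=\sqrt q\cos x+\sqrt{1-q}\cos y$ on $\T_{2\pi}^2$. For $|h|<\max w$ define
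\[
\Gamma_0(h)=\int_{\{w>h\}}w,\qquad X(h)=\frac1{\Gamma_0(h)}\int_{\{w>h\}}\sqrt q\cos x ,
\]
and set
\[
\mathcal V(q)=\frac1{2\pi^2}\int(X-q)^2\,\Gamma_0\,dh,\qquad \mathcal T(q)=\int_0^q\frac{\mathcal V(p)}{2p^2(1-p)^2}\,dp .
\]
We shall see that $\mathcal T$ is finite, continuous and strictly increasing on $[0,1]$.

\begin{theorem}\label{thm3}
Let $\delta_n\to0^+$ and $\delta_n\log(1/\nu_n)\to\infty$. Let $\Om_n$ be solutions of \eqref{NS} with these parameters, such that
\[
\|U_n(0)\|_{L^2}=1,\qquad\|\Om_n(0)\|^2_{L^2}\le\Lambda_0<2 .
\]
Put $t=s/(\delta_n\nu_n)$. Locally uniformly in $s>0$, the fraction of enstrophy outside the four lowest modes tends to zero, and a subsequence of $q_n$ converges to a continuous nonincreasing function $Q(s)$. If $Q(s_0)<1$, then
\begin{equation}\label{ode}
\mathcal T(Q(s))=\big(\mathcal T(Q(s_0))-(s-s_0)\big)_+\qquad\text{for all }s\ge s_0 .
\end{equation}
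If moreover $\|\Om_n(0)\|_{L^2}\to1$ and $q_n(0)\to q_0<1$, then the whole sequence converges and $\mathcal T(Q(s))=(\mathcal T(q_0)-s)_+$.
\end{theorem}

Several remarks are in order.

\begin{itemize}
\item[1.] In Theorem \ref{thm1} one may fix $\eps$ and let $\nu\to0$. The result covers all times and requires neither smoothness nor symmetry. As $L$ depends continuously on $f_0\in L^2$, both outcomes described above occur on open sets independent of $\nu$. By Theorem \ref{thm2}(ii), the exponent in \eqref{stab} is sharp, even for analytic data.

\item[2.] For $\kappa<1$, the distance to the bar state stays bounded by a constant times its initial $H^3$ value, if that value is $\ll\nu^{1/3}$ \cite{CJWZ}. Taking $A_0=\eps=\nu^\beta$ and $r_0=0$ in Theorem \ref{thm2}(i) shows that for $\kappa=1$ no such bound holds for any $\beta<1$, in any norm.

\item[3.] Theorem \ref{thm3} describes a change of order one in the flow, for data which need not be close to a steady state. The heat equation would give $Q'=-2Q(1-Q)$, and $Q$ would never vanish. The true law is $Q'=-2Q^2(1-Q)^2/\mathcal V(Q)$, and it reaches the bar state within a time at most $\mathcal T(1)$. The hypothesis on $\nu_n$ keeps the Reynolds number of the decaying flow large during the transition.

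\item[4.] Some questions remain. The exponent $N$ is not optimized, and we prove no stability statement below the size $\nu$. The selection of a bar state is established to leading order only. The law \eqref{law} says nothing while $A^{3/2}<\eps^{1+\gamma}$, and \eqref{ode} says nothing while $Q=1$. Some such restriction is necessary, because shear flows remain shear flows. We do not treat the neighborhood of the symmetric dipole on the square torus.
\end{itemize}

\subsection{Background and related work}

\subsubsection{Stability of the Kolmogorov flow}
Beck and Wayne \cite{BW} proposed enhanced dissipation as the explanation for the metastability of bar states. The linear theory was completed in \cite{IMM,WZZ,WZ}. For $\kappa<1$, nonlinear stability was proved for perturbations of size $\nu$ in \cite{LX}, of size $\nu^{2/3+}$ in \cite{WZZ}, and of size $\nu^{1/3}$ in \cite{CJWZ}. For $\kappa=1$, Lin and Xu \cite{LX} obtained a damping statement for perturbations of size $O(\nu)$, which leaves out the modes $\e^{\pm\ii x}$. Coti Zelati, Elgindi and Widmayer \cite{CEW} constructed non-shear steady Euler flows near the bar state on the square torus, and showed that the linear decay does not persist nonlinearly. They pointed out that the question of the end state was open in this case. Linear inviscid damping at the symmetric dipole was recently proved by Dahne and Jia \cite{DJ}.

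\subsubsection{The selection problem}
For fixed $\nu$, Foias and Saut \cite{FS} showed that every solution is asymptotic to an eigenspace of the Laplacian. Their theory does not say which element of $\E$ is reached when $\nu$ is small. The role of the vorticity distribution and of the aspect ratio was studied through statistical mechanics and numerics in \cite{YMC,BS}. The sign of $h_3$ plays a similar role here. The closest mathematical work is that of Beck, Cooper and Spiliopoulos \cite{BCS}. They analyze an eight-mode model, derived for vorticities of size $O(\nu)$. To our knowledge, the theorems above are the first selection laws for \eqref{NS} itself in the inviscid limit. For the Euler equations, the orbital stability of elements of $\E$ was studied in \cite{WS,El,WWZ}. We borrow the use of the quartic Casimir from \cite{WS,El}.

\subsubsection{Nonlinear critical layers}
Averaging the viscous term over closed streamlines goes back to Prandtl and Batchelor \cite{Ba}. In the formal theory of nonlinear critical layers \cite{BB,Ha}, it leads to the prediction that a weakly unstable wave on a shear flow eventually grows like $t^{2/3}$; see \cite{GH,CS}. This growth law is thus not our discovery. Theorem \ref{thm2}(ii) proves it in the present setting, and follows it until it saturates.

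\subsection{Main ideas and outline of the proof}

\subsubsection{An adiabatic invariant}
In slow time, the rescaled vorticity $\om=\e^\tau\Om$ solves $\pa_\tau\om=R\{\psi,g\}+\Delta g$. Here $R\gg1$, and $g=\om-\psi$ is small and orthogonal to $\E$. A Casimir $\int G(\om)$ does not see the large term: its derivative is $\ip{\Delta G'(\om)}g$.

Near $w=a\cos x+\cos y$, two linear expressions in $g$ are harmless. The first is $\ip{\cos x}g$, which vanishes. The second is $\ip{\{w,\zeta\}}g$, which is $R^{-1}$ times a time derivative, up to small errors. We therefore look for $G$ and $\zeta$ with
\[
\Delta G'(w)+a^{-1}\cos x=\{w,\zeta\}.
\]
Integration over $\{w>h\}$ determines $G''(h)$. As $a\to0$, the function $G'(w)$ tends to $\frac12\log|\cot\frac y2|$, and the two cat's eyes of $w$ contribute a multiple of $a^{3/2}$ to the Casimir. This is the origin of \eqref{law}. The quadratic errors are controlled by the total dissipation $\int\|\nabla g\|^2d\tau\lesssim\eps^2$, so no mixing estimate is needed.

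\subsubsection{Modulation}
The Fourier coefficient of $\e^{\ii x}$ fluctuates too fast to serve as a modulation parameter. We define the amplitude $a$ through a second Casimir, and the phase through a corrected coefficient $\widetilde z$. Both gain a power of $\eps$ which the estimates need.

\subsubsection{Leaving the bar state}
For the data \eqref{seed}, Arnold's energy--Casimir functional \cite{Ar} is indefinite and viscosity decreases it. As in dissipation-induced instabilities \cite{BKMR}, this forces growth. Combining the functional with $|\widetilde z|^2$ gives a rate which is uniform in $\nu$.

\subsubsection{Organization of the paper}
Section \ref{sec2} states three propositions and deduces Theorems \ref{thm1} and \ref{thm2}. The propositions are proved in Sections \ref{sec3}--\ref{sec5}. Section \ref{sec6} proves Theorem \ref{thm3}. The appendix contains a lemma on the pendulum.

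\section{Main propositions and proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec2}

We write $\ip uv=\int uv$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $\{u,v\}=u_xv_y-u_yv_x$. Constants in $\lesssim$ and $O(\cdot)$ are absolute, except in Section \ref{sec6}, and $\eps$ is small. Solutions are smooth for $t>0$ and continuous in $L^2$. All our functionals are continuous on $L^2$, so it suffices to differentiate them at positive times.

Until Section \ref{sec6} we take $\kappa=1$. Set
\[
\om(\tau)=\e^\tau\Om(\tau/\nu),\qquad\psi=(-\Delta)^{-1}\om,\qquad g=\om-\psi,\qquad R=\e^{-\tau}/\nu .
\]
Since $\{\psi,\om\}=\{\psi,g\}$ and $(\Delta+1)\om=\Delta g$, equation \eqref{NS} becomes
\begin{equation}\label{eq}
\pa_\tau\om=R\{\psi,g\}+\Delta g .
\end{equation}
Hence, for any $G$ with $G''$ bounded,
\begin{equation}\label{cas}
\frac d{d\tau}\int G(\om)=\ip{G'(\om)}{\Delta g}=-\ip{G''(\om)\nabla\om}{\nabla g}.
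\end{equation}
Decompose
\[
\om=\re(z\e^{\ii x})+B\cos(y-y_0)+f,\qquad B\ge0,\quad f\perp\E ,
\]
so that $A=|z|$. Then $g=f+\Delta^{-1}f$ is orthogonal to $\E$, and the Sobolev norms of $f$ and $g$ are comparable. Put $D=\|\nabla f\|$ and $\widehat f_n=\frac1{2\pi^2}\ip f{\cos n(y-y_0)}$, and let
\[
I(\tau)=\sum_{n\ge3,\ n\ \mathrm{odd}}\frac{\widehat f_n}n=\frac1{4\pi^2}\Big\langle f,\log\Big|\cot\frac{y-y_0}2\Big|\Big\rangle .
\]

\begin{proposition}\label{P1}
Let $\|f_0\|\le\eps$, $A_0\le\eps^{2/3}$ and $\nu>0$. Then $\om$ converges in $L^2$ to an element of $\E$. For $0\le\tau\le\tau'\le\infty$,
\begin{gather}
\|f(\tau)\|+\int_\tau^\infty D+\Big(\int_\tau^\infty D^2\Big)^{1/2}\lesssim\eps\e^{-\tau},\label{b1}\\
|A(\tau')^2-A(\tau)^2|\lesssim\eps\e^{-\tau},\qquad|B-1|\lesssim A^2+\eps^{4/3}\lesssim\eps .\label{b2}
\end{gather}
If $A\le\eps^{5/8}$ on $[0,\tau]$, then
\begin{equation}\label{b3}
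|I(\tau)+L(\tau)-L(\infty)|\lesssim\eps^{37/36}.
\end{equation}
\end{proposition}

The next proposition is the core of the paper.

\begin{proposition}\label{P2}
There are absolute constants $\alpha\in(0,\frac1{24}]$, $\gamma_0>0$ and $N\ge2$ with the following property. Assume in addition that $\nu\le\eps^N$. If $\eps^{2/3+\alpha}\le A\le\eps^{2/3-\alpha}$ on an interval $J\subset[0,|\log\eps|]$, then $A^{3/2}+c_*I$ varies by at most $\eps^{1+\gamma_0}$ on $J$.
\end{proposition}

\begin{proposition}\label{P3}
There are absolute constants $c_0,K_0,C_0>0$ with the following property. Let $\Om_0$ be as in \eqref{seed} with $0<A_0\le b$, where
\[
\max(\eps^{9/8},K_0\nu)\le b^{3/2}\le\eps/K_0 .
\]
If $A\le b$ on $[0,T]$ with $T\le1$, then $T\le C_0\eps^{-1}b^{3/2}\log(2b/A_0)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\gamma=\min(\alpha,\gamma_0/3,1/100)$ and $T=|\log\eps|$. Let $[0,\tau_*]$ be the largest subinterval of $[0,T]$ starting at $0$ on which $A\le\eps^{2/3-\alpha}$. By \eqref{b3} and Proposition \ref{P2}, \eqref{law} holds for $\tau_2\le\tau_*$, with $\frac12\eps^{1+2\gamma}$ on the right.

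If $A(\tau)^{3/2}>\eps$ for some $\tau\le\tau_*$, apply this from the last earlier time at which $A^{3/2}=\eps$. As $|L|\lesssim\eps$, we find $A(\tau)^{3/2}\lesssim\eps$. Hence $\tau_*=T$.

After time $T$, \eqref{b2} shows that $A^2$ varies by $O(\eps^2)$, so $A^{3/2}$ varies by $O(\eps^{3/2})$. The function $L$ varies by $O(\eps^9)$. This proves \eqref{law} in general, and also $A\lesssim\eps^{2/3}$. Now \eqref{stab} follows from \eqref{b1} and \eqref{b2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For \eqref{upper} we may assume $A(\infty)^{3/2}>\eps^{1+\gamma}$. Apply \eqref{law} on $[\tau_1,\infty]$, where $\tau_1$ is the last time at which $A^{3/2}=\eps^{1+\gamma}$, or $\tau_1=0$ if there is none. Under the hypothesis of \eqref{final}, \eqref{law} shows that $A^{3/2}$ never descends to $\eps^{1+\gamma}$. So \eqref{law} applies on $[0,\infty]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
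For (i), take $b^{3/2}=\eps/(2C_0k_0|\log\eps|)$. Proposition \ref{P3} shows that $A\le b$ cannot hold on $[0,1]$ when $K_0\nu\le b^{3/2}$.

For (ii), note that $\|f_0\|\le5\eps$ and $L(\tau)=\frac\eps3(1-\e^{-8\tau})+O(\eps^{3/2})$. Take $b^{3/2}=2(5\eps)^{1+\gamma}$. By Proposition \ref{P3}, $A$ first reaches $b$ at a time $\tau_b\lesssim k_0\eps^\gamma|\log\eps|$. For $\tau\ge\tau_b$ we have $L(\tau)-L(\tau_b)\ge-C\eps^{3/2}$. So Theorem \ref{thm1}, applied with $5\eps$, shows that $A^{3/2}$ stays above $(5\eps)^{1+\gamma}$ and that
\[
A(\tau)^{3/2}=c_*\big(L(\tau)-L(\tau_b)\big)+O(\eps^{1+\gamma}).
\]
Since $|L|\lesssim k_0\eps^{1+\gamma}|\log\eps|$ on $[0,\tau_b]$, this proves (ii).
\end{proof}

\section{Basic estimates}\label{sec3}

\subsection{Proof of Proposition \ref{P1}}
Pair \eqref{eq} with $g$ and with $\psi$. All frequencies of $f$ satisfy $|k|^2\ge2$, so
\begin{equation}\label{energy}
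\frac d{d\tau}\ip fg=-2\|\nabla g\|^2\le-2\ip fg,\qquad\frac d{d\tau}\|\nabla\psi\|^2=-2\ip fg .
\end{equation}
This gives \eqref{b1}; for $\int D$, sum over unit intervals. It also shows that $A^2+B^2$ varies by $O(\eps^2\e^{-2\tau})$ after time $\tau$. The Fourier coefficients of $\om$ in $\E$ have derivatives $O(R\|g\|)$, which are integrable. Hence $\om$ converges.

Choose $G$ with $G''$ bounded and $G(\xi)=\xi^4$ on $[-3,3]$. Then
\begin{equation}\label{quartic}
\int G(\om)=\frac{3\pi^2}2(A^2+B^2)^2+3\pi^2A^2B^2+O(\|f\|).
\end{equation}
By \eqref{cas}, the left side has derivative $O(D+D^2)$. So $A^2B^2$ varies by $O(\eps\e^{-\tau})$ after time $\tau$. By continuity $(A,B)$ stays near $(0,1)$, where $A^2$ is a smooth function of $A^2+B^2$ and $A^2B^2$. This proves \eqref{b2}.

For \eqref{b3}, fix $n\ge2$. Let $G_n'$ be the $n$-th Chebyshev polynomial, cut off within distance $n^{-2}$ outside $[-1,1]$. Then $G_n'(\cos y)=\cos ny$, and $|G_n''|+|G_n'''|\lesssim n^4$ by Markov's inequality. The function $p=\om-\cos(y-y_0)$ satisfies $\|p\|\lesssim\eps^{5/8}$ and $\|p\|_{H^1}\lesssim\eps^{5/8}+D$. By Taylor's formula and \eqref{cas}, the quantity $v_n=\int G_n(\om)-\int G_n(\cos y)$ satisfies
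\begin{align*}
v_n&=2\pi^2\widehat f_n+O(n^4\eps^{5/4}),\\
\dot v_n&=-2\pi^2(n^2-1)\widehat f_n+O\big(n^4(\eps^{5/8}+D)D\big).
\end{align*}
Duhamel's formula and \eqref{b1} give $|\widehat f_n-h_n\e^{-(n^2-1)\tau}|\lesssim n^4\eps^{5/4}$. We use this for $n\le n_0=\eps^{-1/18}$, and the Cauchy--Schwarz inequality for $n>n_0$. The total error is $O(n_0^4\eps^{5/4}+\eps n_0^{-1/2})=O(\eps^{37/36})$. \qed

\subsection{A corrected Fourier coefficient}
From now on we translate in $y$ at each time so that $y_0=0$. This adds a term $Rc_2\om_y$ to the right side of \eqref{eq}. Pairing with $\sin y$ gives $2\pi^2Bc_2=-\ip{\{\psi,\sin y\}}g$, so
\begin{equation}\label{c2}
|c_2|\lesssim\eps .
\end{equation}

Fix $\xi_1,\xi_2\in C_c^\infty(-1,1)$. We take $\xi_1$ odd with $\xi_1(Y)=Y$ near $0$, and $\xi_2$ even with integral $2\pi$. For $0<r<\frac12$, define a smooth periodic function by
\[
\Upsilon(y)=\frac{1-\xi_1'(y/r)-\xi_1'((y-\pi)/r)}{\sin y}-\frac\ii r\,\xi_2(y/r),\qquad-\frac\pi2\le y\le\frac{3\pi}2 .
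\]
Its real part is odd, so $\int\Upsilon\,dy=-2\pi\ii$. We have $|\Upsilon^{(j)}|\lesssim(r+|\sin y|)^{-1-j}$ for $j=0,1$. Since $\xi_2(y/r)\sin y$ is odd,
\begin{equation}\label{Xi}
\Upsilon\sin y=1-\Xi',\qquad|\Xi|\lesssim r,\quad|\Xi'|\lesssim1,
\end{equation}
for some $\Xi$ supported within distance $r$ of $\{0,\pi\}$. Set
\[
\widetilde z=\frac\ii{2\pi^2}\ip{\e^{-\ii x}\Upsilon}\om=z+\frac\ii{2\pi^2}\ip{\e^{-\ii x}\Upsilon}f .
\]

\begin{lemma}\label{Lz}
Let $\bar f=\bar f(\tau,y)$ be smooth, of mean zero and orthogonal to $\E$. Put $\bar g=\bar f+\Delta^{-1}\bar f$ and $\widetilde f=f-\bar f$. Then
\begin{gather*}
|\widetilde z-z|\lesssim\min\big(r^{-1/2}\|\widetilde f\|,\ |\log r|\,\|\nabla\widetilde f\|\big),\\
\Big|\frac1R\frac{d\widetilde z}{d\tau}-\frac\ii{2\pi^2}\ip{\e^{-\ii x}\Upsilon}{\bar g_y\psi_x}\Big|\lesssim\big(r^{3/2}+Ar^{-1/2}+\eps r^{-3/4}+R^{-1}r^{-3/2}\big)\|\nabla\widetilde f\| .
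\end{gather*}
\end{lemma}

\begin{proof}
Functions of $y$ alone are annihilated by $\e^{-\ii x}\Upsilon$. The first bound thus follows from $\|\Upsilon\|\lesssim r^{-1/2}$, $\|\Upsilon\|_{L^1}\lesssim|\log r|$ and the trace inequality
\begin{equation}\label{trace}
\sup_y\|u(\cdot,y)\|_{L^2_x}\lesssim\|u\|_{H^1}.
\end{equation}
With $\widetilde g=g-\bar g$, we have $\{\psi,g\}=\bar g_y\psi_x+\sin y\,\widetilde g_x+\{\psi-\cos y,\widetilde g\}$. By \eqref{Xi} and $\widetilde g\perp\E$,
\[
\ip{\e^{-\ii x}\Upsilon}{\sin y\,\widetilde g_x}=\ii\ip{\e^{-\ii x}(1-\Xi')}{\widetilde g}=\ii\ip{\e^{-\ii x}\Xi}{\widetilde g_y}=O(r^{3/2}\|\nabla\widetilde f\|).
\]
The gradient of $\psi-\cos y$ is $O(A)$ in $L^\infty$ plus $O(\eps)$ in $L^4$, and $\|\Upsilon\|_{L^4}\lesssim r^{-3/4}$. This gives the second and third terms. By \eqref{c2}, the drift $c_2\om_y$ contributes $O(\eps r^{-1/2}\|\nabla\widetilde f\|)$. The viscous term gives the last one, since $\|\Upsilon\|_{H^1}\lesssim r^{-3/2}$.
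\end{proof}

\section{The adiabatic invariant}\label{sec4}

\subsection{Functions attached to the cat's eye}
Let $W,\Gamma,M$ be as in \eqref{const}, and set
\[
\mu=M/\Gamma,\qquad S=\mu'(W)Y^2-\mu(W)+\cos x .
\]
For $0<\eta<\frac14$, let $\theta_\eta(\sigma)\in[0,1]$ be smooth with $|\theta_\eta'|\lesssim1/\eta$. We require it to vanish within distance $\eta$ of $\{-1,1\}$, and to equal $1$ at distance at least $2\eta$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{Lpend}
{\rm(i)} The function $\mu$ is continuous on $(-\infty,1]$ and smooth except at $-1$, with $\mu(1)=1$. On $[-2,1]$ we have $|\mu'|\lesssim\log(2+|\sigma+1|^{-1})$. For $\sigma\le-2$ we have $\mu=-\frac1{4\sigma}+O(|\sigma|^{-3})$, and this expansion may be differentiated. Moreover
\[
\int\mu(W)\sin^2x\,dxdY=\K,\qquad|\{\theta_\eta(W)\ne1\}|\lesssim\eta|\log\eta| .
\]
{\rm(ii)} There are $K_1\ge1$ and $\zeta\in L^2(\T_{2\pi}\times\R)$, odd in $x$ and odd in $Y$, such that $\zeta^\eta=\theta_\eta(W)\zeta$ is smooth and
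\[
\{W,\zeta^\eta\}=\theta_\eta(W)S,\qquad\|\zeta-\zeta^\eta\|\lesssim\eta^{1/3},\qquad|\nabla\zeta^\eta|\lesssim\frac{\eta^{-K_1}}{1+|Y|}.
\]
For $|Y|\ge3$ we have $\zeta^\eta=Y^{-1}\sin x+O(|Y|^{-3})$.
\end{lemma}

\subsection{The Casimir and its corrector}
Put $\rho=\eps^{1/3}$. The small number $\alpha$ is fixed at the end of this section. We write $X\preceq X'$, or $X=\wO(X')$, if $|X|\le C\eps^{-C\alpha}X'$ with $C$ absolute. Powers of $|\log\eps|$ are absorbed in this notation by taking $\eps$ small.

Let $\frac12\eps^{2/3+\alpha}\le a\le2\eps^{2/3-\alpha}$, and define
\[
w_a=a\cos x+\cos y,\qquad d=\rho+|\sin y|,\qquad\varpi(\xi)=\rho^2+(1-|\xi|)_+ .
\]
Then $d^2\preceq\varpi(w_a)\preceq d^2$ and $|\nabla w_a|\preceq d$. By \eqref{trace},
\begin{equation}\label{hardy}
\|1/d\|\lesssim\rho^{-1/2},\qquad\|u/d\|\lesssim\rho^{-1/2}\|u\|_{H^1},\qquad\|u/d\|_{L^1}\preceq\|u\|_{H^1}.
\end{equation}
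We call a Lipschitz function $k$ on $\R$ \emph{admissible} if $|k|\preceq1/\varpi$ and $|k'|\preceq\rho^{-2}/\varpi$. In that case
\begin{equation}\label{adm}
|k(w_a)|\preceq d^{-2},\qquad|k(w_a+v)-k(w_a)|\preceq\rho^{-2}d^{-2}|v|\quad\text{for all }v\in\R .
\end{equation}
Indeed, use the bound on $k'$ if $|v|\le\varpi(w_a)/2$, and $|k|\preceq\rho^{-2}$ otherwise.

Take $\eta=\eps^{10}$. Let $\hat\mu$ be $\mu$, replaced by its linear interpolant on $[-1-\eta,-1+\eta]$ and extended by $(2-\sigma)_+$ for $\sigma\ge1$. Let $\chi'=\hat\mu$ with $\chi(0)=0$. Define $G_a$ by $G_a(0)=0$ and
\[
G_a'(\xi)=\chi(\sigma_+)-\chi(\sigma_-),\qquad\sigma_\pm=\frac{\pm\xi-1}a .
\]
The substitution $Y=2a^{-1/2}\sin(y/2)$ gives exactly $w_a=1+aW(x,Y)$. The shift $\mathcal S(x,y)=(x+\pi,y+\pi)$ changes the sign of $w_a$. Hence
\[
G_a'(w_a)=\chi(W)-\chi(W)\circ\mathcal S .
\]
Define the corrector by
\[
\zeta_a=\zeta_a^++\zeta_a^+\circ\mathcal S,\qquad\zeta_a^+=a^{-3/2}\cos(y/2)\,\zeta^\eta(x,Y).
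\]
As $\zeta^\eta$ is odd in $Y$, the function $\zeta_a^+$ is smooth and $2\pi$-periodic. Also $\zeta_a$ is odd in $x$ and odd in $y$.

\begin{lemma}\label{LG}
The functions $G_a''$ and $\pa_aG_a'$ are admissible. With $\gamma_1=1/(12K_1)$,
\begin{gather}
\big\|G_a'(w_a)-\tfrac12\log|\cot\tfrac y2|\big\|\preceq\rho^{1/2},\qquad\ip{G_a'(w_a)}{\cos x}=2\K a^{1/2}+O(a),\label{G1}\\
\big\|\pa_y^2[G_a'(w_a)]+a^{-1}\cos x-\{w_a,\zeta_a\}\big\|\preceq\rho^{1/2},\label{G2}\\
\|\zeta_a\|\preceq\rho^{-5/2},\qquad\|\nabla\zeta_a\|+\|\pa_a\zeta_a\|\le\eps^{-C},\label{G3}\\
|\ip{\zeta_a}{u_x}|\preceq\rho^{-5/2+\gamma_1}\|u\|_{H^1}.\label{G4}
\end{gather}
\end{lemma}

\begin{proof}
With $n(\sigma)=\sigma\hat\mu(\sigma)+\frac14$, we have
\[
G_a''=a^{-1}\big(\hat\mu(\sigma_+)+\hat\mu(\sigma_-)\big),\qquad\pa_aG_a'=-a^{-1}\big(n(\sigma_+)-n(\sigma_-)\big).
\]
By Lemma \ref{Lpend}, $|\hat\mu|+|n|\lesssim(1+(-\sigma)_+)^{-1}$ and $|\hat\mu'|+|n'|\lesssim|\log\eps|(1+|\sigma|)^{-2}$. This gives admissibility.

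For $|y|\le\pi$, $|Y|$ is comparable to $|y|/\sqrt a$. We shall use the following consequence. If a function of $(x,Y)$ is bounded in $L^2(|Y|\le3)$ and is $O(1/|Y|)$ for $|Y|\ge3$, then its norm in $L^2(dxdy)$ is $O(a^{1/4})$.

This applies to $\chi(W)+\frac14\log(Y^2/2)$ minus a suitable constant. Subtracting the shift by $\mathcal S$ gives the first part of \eqref{G1}. Next, integration by parts gives
\[
\ip{G_a'(w_a)}{\cos x}=2\int\hat\mu(W)\sin^2x\,dxdy .
\]
We have $dy=\sqrt a\,dY+(1-\cos\frac y2)\,dy$ and $|\hat\mu(W)|\lesssim a/(a+y^2)$. So the second part of \eqref{G1} follows from Lemma \ref{Lpend}(i).

For \eqref{G2}, note that $Y_y=a^{-1/2}\cos\frac y2$ and $Y_{yy}=-Y/4$. Put $\hat S=\pa_Y^2[\chi(W)]+\cos x$, which equals $S$ wherever $\theta_\eta(W)\ne0$. Then
\begin{align*}
\pa_y^2[\chi(W)]+a^{-1}\cos^2\tfrac y2\,\cos x&=a^{-1}\cos^2\tfrac y2\;\hat S+\tfrac14Y^2\hat\mu(W),\\
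\{w_a,\zeta_a^+\}&=a^{-1}\cos^2\tfrac y2\;\theta_\eta(W)\hat S+\tfrac14Y\zeta^\eta\sin x .
\end{align*}
The term $a^{-1}(1-\theta_\eta(W))\hat S$ has norm $O(a^{-1}\eta^{1/3})$, which is negligible. For $|Y|\ge3$,
\[
\tfrac14Y^2\hat\mu(W)-\tfrac14Y\zeta^\eta\sin x=\tfrac18-\tfrac14\sin^2x+O(Y^{-2})=\tfrac18\cos2x+O(Y^{-2}).
\]
Therefore
\[
\pa_y^2[\chi(W)]+a^{-1}\cos^2\tfrac y2\,\cos x-\{w_a,\zeta_a^+\}=\tfrac18\cos2x+O_{L^2}(a^{1/4}).
\]
Subtract from this identity its shift by $\mathcal S$. The terms $\frac18\cos2x$ cancel, and $\cos^2\frac y2+\sin^2\frac y2=1$. This gives \eqref{G2}.

The bounds \eqref{G3} follow from Lemma \ref{Lpend}(ii). For \eqref{G4}, let $\zeta_a^\flat$ be defined like $\zeta_a$, with $\eta$ replaced by $\eta_1=\rho^{1/(4K_1)}$. Then
\[
\|\zeta_a-\zeta_a^\flat\|\preceq\rho^{-5/2}\eta_1^{1/3}=\rho^{-5/2+\gamma_1},\qquad|\pa_x\zeta_a^\flat|\preceq\eta_1^{-K_1}\rho^{-2}d^{-1}=\rho^{-9/4}d^{-1}.
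\]
Integrate by parts in $\ip{\zeta_a^\flat}{u_x}$ and use \eqref{hardy}.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}
Put $\D=D+\eps$. By \eqref{b1} and \eqref{b2}, on $J$ we have
\begin{equation}\label{Dint}
\int_J\D^2\,d\tau\preceq\rho^6,\qquad\|f\|\lesssim\rho^3\le\D,\qquad|B-1|\preceq\rho^4 .
\end{equation}

\emph{Step 1. The amplitude.} Fix a smooth convex $\Theta$ which vanishes on $(-\infty,-2]$ and satisfies $\Theta'=1$ on $[-1,\infty)$. Let
\[
H(\xi)=\rho^2\Theta\big((\xi-1)/\rho^2\big),\qquad j(a)=\int H(w_a).
\]
Then $H''$ is admissible, and $j'(a)=a\int H''(w_a)\sin^2x$. When $\cos x\ge0$ and $y$ runs over $[0,\pi]$, the value $w_a$ crosses the whole support of $H''$, with speed $\preceq\rho$. Hence $j'(a)\succeq\rho$.

Translate in $x$ for the moment so that $z=A$. Then $\om=w_A+f_1$, with $\|f_1\|\lesssim\rho^3$ and $\|f_1\|_{H^1}\lesssim\D$. The function $H'(w_A)$ is bounded and supported where $|y|\preceq\rho$. By Taylor's formula and \eqref{trace},
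\[
\Big|\int H(\om)-j(A)\Big|\le\int H'(w_A)|f_1|+C\rho^{-2}\|f_1\|^2\preceq\rho\min(\rho^{5/2},\D).
\]
So there is a unique $a(\tau)\in[A/2,2A]$ with $j(a)=\int H(\om)$, and it satisfies $|a-A|\preceq\min(\rho^{5/2},\D)$.

\emph{Step 2. The phase.} Apply Lemma \ref{Lz} with $r=\rho$ and $\bar f=0$. Since $R^{-1}\le\nu/\eps\le\rho^3$ on $J$,
\[
|\widetilde z-z|\preceq\min(\rho^{5/2},\D),\qquad R^{-1}|d\widetilde z/d\tau|\preceq\rho^{3/2}\D .
\]
In particular $|\widetilde z|\ge A/2$. We translate in $x$ at each time so that $\widetilde z>0$. In this frame
\begin{equation}\label{frame}
\pa_\tau\om=R\{\psi,g\}+R(c_1\om_x+c_2\om_y)+\Delta g,\qquad|c_1|\preceq\rho^{-1/2}\D .
\end{equation}
Write $p=\om-w_a=p_1+f$ with $p_1\in\E$, and let $P=\|p/d\|$. The bounds above and \eqref{hardy} give
\begin{equation}\label{p}
\|p_1\|_{L^\infty}\preceq\min(\rho^{5/2},\D),\qquad\|p\|_{H^1}\preceq\D,\qquad P\preceq\min(\rho^2,\rho^{-1/2}\D).
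\end{equation}
For admissible $k$, it follows from \eqref{adm} and \eqref{p} that
\begin{equation}\label{lin}
\begin{gathered}
\|k(w_a)\nabla w_a\|\preceq\rho^{-1/2},\\
\|k(\om)\nabla\om-k(w_a)\nabla w_a\|\preceq\rho^{-2}(\|\nabla p\|+P)\preceq\rho^{-5/2}\D .
\end{gathered}
\end{equation}
With $k=H''$, \eqref{cas} and $j'\succeq\rho$ give
\begin{equation}\label{adot}
|\dot a|\preceq\rho^{-3/2}\D+\rho^{-7/2}\D^2 .
\end{equation}

\emph{Step 3. The invariant and its value.} Let $\Phi$ be a primitive of $a\mapsto\ip{G_a'(w_a)}{\cos x}$, and set
\[
\mathcal J(\tau)=\int\big[G_a(\om)-G_a(w_a)\big]+\Phi(a),\qquad a=a(\tau).
\]
Expand $G_a(w_a+p)$ to first order in $p$. Where $|p|\le\varpi(w_a)/2$, the remainder is $\wO(p^2/d^2)$. Elsewhere $|p|\le2|f|$, because $|p_1|\le\rho^2/4$, and the remainder is $\wO(\rho^{-2}f^2)$. Its integral is thus $\wO(\rho^4)$.

By \eqref{G1}, \eqref{Dint} and \eqref{p}, we have $\ip{G_a'(w_a)}{p_1}=\wO(\rho^{7/2})$; the $\sin x$ component drops out by parity. The same bounds give
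\[
\ip{G_a'(w_a)}f=2\pi^2I+\wO(\rho^{7/2}),\qquad\Phi(a)=\tfrac43\K A^{3/2}+\mathrm{const}+\wO(\rho^{7/2}).
\]
Hence
\begin{equation}\label{value}
\mathcal J=\tfrac43\K\big(A^{3/2}+c_*I\big)+\mathrm{const}+\wO(\rho^{7/2}).
\end{equation}

\emph{Step 4. Its derivative.} By \eqref{cas} and the choice of $\Phi$,
\[
\dot{\mathcal J}=-\ip{G_a''(\om)\nabla\om}{\nabla g}+\dot a\int\big[(\pa_aG_a)(\om)-(\pa_aG_a)(w_a)\big].
\]
Since $\pa_aG_a'$ is admissible, the last integral is
\[
\preceq\int\big(d^{-2}|p|+\rho^{-2}d^{-2}p^2\big)\preceq\rho^{-1/2}P+\rho^{-2}P^2\preceq\min(\rho^{3/2},\rho^{-1}\D).
\]
By \eqref{adot}, its product with $\dot a$ is $\wO(\rho^{-5/2}\D^2)$.

In the first term we use \eqref{lin} to replace $\om$ by $w_a$. The $x$-derivatives contribute $\wO(\rho^{1/2}\D)$, since $\|\pa_x[G_a'(w_a)]\|\preceq\|\rho^2d^{-2}\|\preceq\rho^{1/2}$. For the $y$-derivatives we use \eqref{G2} and $\ip{\cos x}g=0$. As $\rho^{1/2}\D\le\rho^{-5/2}\D^2$, we obtain
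\begin{equation}\label{Jdot}
\dot{\mathcal J}=-\ip{\zeta_a}{\{w_a,g\}}+\wO(\rho^{-5/2}\D^2).
\end{equation}

\emph{Step 5. Averaging.} Being odd in each variable, $\zeta_a$ annihilates all functions of $x$ alone or of $y$ alone. Pairing \eqref{frame} with $\zeta_a$ therefore gives
\begin{align*}
\ip{\zeta_a}{\{w_a,g\}}={}&R^{-1}\ip{\zeta_a}{\pa_\tau f}+R^{-1}\ip{\nabla\zeta_a}{\nabla g}\\
&-\ip{\zeta_a}{\{\psi-w_a,g\}}-c_2\ip{\zeta_a}{f_y}-c_1\ip{\zeta_a}{f_x}.
\end{align*}
We integrate over a subinterval of $J$, and integrate the first term by parts in $\tau$. By \eqref{G3}, \eqref{adot} and $R^{-1}\le\nu/\eps$, the first two terms contribute $O(\nu\eps^{-C})$. This is at most $\eps^2$ if $N$ is large.

We have $\|\nabla(\psi-w_a)\|_{L^\infty}\lesssim\|p\|_{H^1}\preceq\D$ and $|c_2|\lesssim\D$. So the next two terms are $\wO(\rho^{-5/2}\D^2)$. By \eqref{G4} and \eqref{frame}, the last term is $\wO(\rho^{-3+\gamma_1}\D^2)$.

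By \eqref{Dint} and \eqref{Jdot}, $\mathcal J$ varies by $\wO(\rho^{3+\gamma_1})$ on $J$. By \eqref{value}, so does $A^{3/2}+c_*I$. Taking $\alpha$ small enough proves the proposition with $\gamma_0=\gamma_1/6$. \qed

\section{Growth of a small transverse mode}\label{sec5}

We prove Proposition \ref{P3}. Proposition \ref{P1} and Lemma \ref{Lz} apply with $5\eps$ in place of $\eps$. Throughout, $\tau\le T\le1$ and $y_0=0$.

\subsection{An indefinite energy--Casimir functional}
Put $\eps_\tau=\eps\e^{-8\tau}$ and $\bar f=\eps_\tau\cos3y$. The shear flow $\bar\om=\cos y+\bar f$ solves \eqref{eq}, and
\[
\bar\psi=\cos y+\tfrac19\bar f,\qquad\bar g_y=-\eps_\tau m\sin y,\qquad m(y)=\frac{8\sin3y}{3\sin y}.
\]
The mean of $m$ is $8/3$. Both $\bar\om$ and $\bar\psi$ are polynomials in $\cos y$, close to the identity. Hence there is $G(\tau,\xi)=\frac12\xi^2+\eps\widetilde G(\tau,\xi)$, with $\widetilde G$ and its derivatives uniformly bounded, such that $G'(\bar\om)=\bar\psi$. Here primes denote $\pa_\xi$. Differentiating in $y$ gives $\eps\widetilde G''(\bar\om)=-\eps_\tau m+O(\eps^2)$.

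Define the translation invariant quantities
\[
E_1=\|\nabla\psi\|^2-\|\nabla\bar\psi\|^2,\qquad\mathcal A_0=\int\big[G(\om)-G(\bar\om)\big]-\tfrac12E_1,\qquad\mathcal A=\mathcal A_0+E_1^2 .
\]
Write $p=\om-\bar\om=\re(z\e^{\ii x})+(B-1)\cos y+\widetilde f$, and put $\widetilde g=g-\bar g$. Let $F^2=\|\widetilde f\|^2+(B-1)^2$. We know that $F\lesssim\eps$ and $A\le b\le\eps^{2/3}$.

\begin{lemma}\label{LA}
There are absolute constants $c,C>0$ such that
\begin{gather}
cF^2-C\eps A^2\le\mathcal A\le CF^2-c\eps A^2,\label{A1}\\
\dot{\mathcal A}\le-c\|\nabla\widetilde f\|^2+C\eps(A^2+F^2).\label{A2}
\end{gather}
\end{lemma}

\begin{proof}
Since $G'(\bar\om)=\bar\psi$,
\[
\mathcal A_0=\tfrac12\ip{\widetilde f}{\widetilde g}+\eps\int\big[\widetilde G(\om)-\widetilde G(\bar\om)-\widetilde G'(\bar\om)p\big].
\]
The integrand equals $\frac12\widetilde G''(\bar\om)p^2+O(\min(p^2,|p|^3))$. Therefore
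\[
\mathcal A_0=\tfrac12\ip{\widetilde f}{\widetilde g}-\tfrac{8\pi^2}3\eps_\tau A^2+O\big(\eps(\eps A^2+A^3+AF+F^2)\big).
\]
Also $E_1=4\pi^2(B-1)+O(\eps F+A^2+F^2)$. These two formulas give \eqref{A1}.

Next, $\Delta\bar g=\pa_\tau\bar\om$, so \eqref{cas} gives
\[
\dot{\mathcal A}_0=\int\big[G_\tau(\om)-G_\tau(\bar\om)\big]+\ip{G'(\om)-\psi}{\pa_\tau\bar\om}+\ip{G'(\om)-\psi}{\Delta\widetilde g}.
\]
In the first two terms, the part linear in $p$ is
\[
\ip{G'_\tau(\bar\om)+G''(\bar\om)\pa_\tau\bar\om-\pa_\tau\bar\psi}p=\ip{\pa_\tau[G'(\bar\om)-\bar\psi]}p=0,
\]
and the rest is $O(\eps\|p\|^2)$. We have $G'(\om)-\psi=\widetilde g+\eps(\widetilde G'(\om)-\widetilde G'(\bar\om))$. So the third term is $-\|\nabla\widetilde g\|^2+O(\eps\|p\|_{H^1}\|\nabla\widetilde g\|)$. Finally $|E_1|\lesssim\|p\|$, and \eqref{energy} gives $|\dot E_1|\lesssim\eps\|\widetilde f\|$. This proves \eqref{A2}.
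\end{proof}

\subsection{Proof of Proposition \ref{P3}}
Apply Lemma \ref{Lz} with $r=\sqrt b$ and the present $\bar f$. The hypotheses give $A\le r^2$, $\eps\le r^{8/3}$ and $R^{-1}\le r^3$. By \eqref{Xi},
\begin{align*}
\frac\ii{2\pi^2}\ip{\e^{-\ii x}\Upsilon}{\bar g_y\psi_x}&=-\frac{\ii\eps_\tau}{2\pi^2}\ip{\e^{-\ii x}(1-\Xi')m}{\psi_x}\\
&=\tfrac83\eps_\tau z+O(\eps rA+\eps\|\widetilde f\|).
\end{align*}
Hence
\begin{equation}\label{zdot}
\frac1R\frac{d\widetilde z}{d\tau}=\tfrac83\eps_\tau z+O\big(\eps rA+r^{3/2}\|\nabla\widetilde f\|\big),\qquad|\widetilde z-z|\lesssim r^{-1/2}F .
\end{equation}
Let $\vartheta\in(0,1)$ be a small absolute constant, and set
\[
\mathcal L=\vartheta\nu\eps r^{-3}|\widetilde z|^2-\mathcal A .
\]
The coefficient $\vartheta\nu\eps r^{-3}$ is at most $\eps$. If $c_0$ is small, \eqref{A1} gives $\mathcal L(0)\gtrsim\eps A_0^2>0$.

Suppose that $\mathcal L>0$ at some time. Then \eqref{A1} and \eqref{zdot} give $F^2\lesssim\eps A^2+(\eps/r)F^2$. As $\eps/r$ is small, it follows that
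\[
F^2\lesssim\eps A^2,\qquad|\widetilde z-z|\lesssim(\eps/r)^{1/2}A,\qquad\mathcal L\lesssim\eps A^2 .
\]
By \eqref{zdot} and Young's inequality,
\[
\frac1R\frac d{d\tau}|\widetilde z|^2\ge c\eps A^2-C\eps^{-1}r^3\|\nabla\widetilde f\|^2 .
\]
Since $\nu R=\e^{-\tau}$, this and \eqref{A2} yield
\[
\dot{\mathcal L}\ge\big(c\vartheta\eps r^{-3}-C\big)\eps A^2+(c-C\vartheta)\|\nabla\widetilde f\|^2 .
\]
Choose $\vartheta$ small, and then $K_0$ large. As $\eps r^{-3}\ge K_0$, we get $\dot{\mathcal L}\ge c\eps r^{-3}\mathcal L$. So $\mathcal L$ stays positive, and
\[
\eps b^2\gtrsim\mathcal L(T)\gtrsim\eps A_0^2\exp(c\eps b^{-3/2}T).
\]
Taking logarithms proves the proposition. \qed

\section{Nearly square tori}\label{sec6}

We prove Theorem \ref{thm3}, and mostly omit the index $n$. Constants may depend on $\Lambda_0$ and on an upper bound $s_1$ for $s=\delta\tau$.

\subsection{The function $\mathcal T$}
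For $w=A\cos x+B\cos y$ with $A,B>0$, let
\[
\Gamma_1(h)=\int_{\{w>h\}}A\cos x,\qquad\Gamma_2(h)=\int_{\{w>h\}}B\cos y,
\]
and put $\Gamma_0=\Gamma_1+\Gamma_2$ and $X=\Gamma_1/\Gamma_0$. Integration by parts gives, for every function $k$,
\begin{equation}\label{coarea}
\int k(w)w_x^2=\int k\,\Gamma_1\,dh,\qquad\int k(w)w_y^2=\int k\,\Gamma_2\,dh .
\end{equation}
Thus $0\le X\le1$, and $\Gamma_0\,dh/(2\pi^2(A^2+B^2))$ is a probability measure. Denote its expectation by $\mathbb E$. Then $\mathbb EX=q:=A^2/(A^2+B^2)$, and the variance of $X$ is $\mathcal V(q)$.

The function $\mathcal V$ is continuous, and $\mathcal V(q)=\mathcal V(1-q)$. It is positive for $q\ne\frac12$, because $X\to A/(A+B)\ne q$ as $h\uparrow\max w$.

Normalize $A^2+B^2=1$. For $h\ge0$, the mean of $w$ over $\{w>h\}$ is at least its mean over $\{w>0\}$, which is bounded below. So $X\lesssim\sqrt q$ for $h\ge0$, and hence for all $h$, since $X$ is even. Therefore $\mathcal V\le\mathbb EX^2\lesssim q^{3/2}$. It follows that $\mathcal T$ is finite, continuous and strictly increasing on $[0,1]$.

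\subsection{Compactness}
Set $\om(\tau,x,y)=\e^\tau\Om(\tau/\nu,\kappa x,y)$ on $\T_{2\pi}^2$. Then \eqref{eq} and \eqref{cas} hold with $R=\e^{-\tau}/(\kappa\nu)$, and with $\Delta$ and $\nabla$ replaced by $\Delta_\delta=(1+\delta)\pa_x^2+\pa_y^2$ and the corresponding gradient $\nabla_\delta$. Let $E=\ip\om\psi$, $Z=\ip\om g$ and $\Lambda=\|\om\|^2/E=1+Z/E$. Then
\[
\dot E=-2Z,\qquad\dot Z=-2\|\nabla_\delta g\|^2,\qquad\dot\Lambda=-2\sum_k(\lambda_k-\Lambda)^2\pi_k .
\]
Here $\lambda_k$ are the eigenvalues of $-\Delta_\delta$, and $\pi_k$ is the fraction of energy in mode $k$. This is the Dirichlet quotient identity of \cite{FS}.

No eigenvalue lies in $(1+\delta,2)$, so $\sum(\lambda_k-1-\delta)(\lambda_k-2)\pi_k\ge0$. This gives $\dot\Lambda\le-2(2-\Lambda)(\Lambda-1-\delta)_+$. With $c=2(2-\Lambda_0)$, we deduce
\begin{equation}\label{Lam}
\Lambda(\tau)-1\le\delta+(\Lambda(0)-1)\e^{-c\tau}.
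\end{equation}
In particular $E$ is bounded above and below for $s\le s_1$.

Write $\om=w_n+f$, where $w_n=A_n\cos(x-x_0)+B_n\cos(y-y_0)$ with $A_n,B_n\ge0$, and $f\perp\E$. Let $u_n=g/\delta$, regarded as a function of $s$. Put $\tau_\delta=c^{-1}|\log\delta|$ and $s_\delta=\delta\tau_\delta$, which tends to $0$. By \eqref{Lam}, $Z\lesssim\delta$ for $\tau\ge\tau_\delta$. So for $s\ge s_\delta$,
\begin{equation}\label{un}
\|f\|\lesssim\sqrt\delta,\qquad\|f\|_{H^1}\lesssim\delta\|u_n\|_{H^1},\qquad\int_{s_\delta}^\infty\|u_n\|_{H^1}^2\,ds\lesssim1 .
\end{equation}
For $G''$ bounded, \eqref{cas} reads
\begin{equation}\label{cas2}
\frac d{ds}\int G(\om)=-\ip{G''(\om)\nabla_\delta\om}{\nabla_\delta u_n}=O\big(\|u_n\|_{H^1}+\delta\|u_n\|_{H^1}^2\big).
\end{equation}
Apply this with $G=\xi^2$, and with $G=\xi^4$ on the range of $w_n$. By \eqref{quartic}, both $A_n^2+B_n^2$ and $A_n^2B_n^2$ have modulus of continuity $C|s-s'|^{1/2}+o(1)$ on $[s_\delta,s_1]$. Hence $|A_n^2-B_n^2|$ is equicontinuous up to $o(1)$. So is $A_n^2-B_n^2$, which is continuous and can change sign only by passing through zero.

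Along a subsequence, $(A_n,B_n)$ thus converges locally uniformly on $(0,\infty)$ to a continuous pair $(A,B)\ne(0,0)$. Then $q_n\to Q=A^2/(A^2+B^2)$. The function $(\Lambda-1)/\delta=q_n+O(\|f\|^2/\delta)$ is nonincreasing, and $\|f\|^2/\delta\to0$ in $L^1(ds)$ by \eqref{un}. So $Q$ is nonincreasing.

Suppose that $\Lambda(0)\to1$. Then $\|f\|\to0$ uniformly from $\tau=0$ on. Summing $\int_j^{j+1}\|\nabla_\delta g\|^2\le Z(j)/2$ and using \eqref{Lam}, we get
\[
\int_0^{\tau_\delta}\big(\|\nabla g\|+\|\nabla g\|^2\big)\,d\tau\lesssim\sqrt\delta\,(1+\tau_\delta)+\sqrt{\Lambda(0)-1}\to0 .
\]
By \eqref{cas}, the equicontinuity then extends to $[0,s_1]$, and $Q(0+)=\lim q_n(0)$. It remains to prove \eqref{ode}.

\subsection{The limit equation}
Let $J$ be a compact interval on which $0<Q<1$. Translate at each time so that $x_0=y_0=0$. This adds a term $R\,\mathbf c\cdot\nabla\om$ to the equation. Pairing with $\sin x$ and $\sin y$ gives $|\mathbf c|\lesssim\|g\|$. Along a further subsequence, $u_n\rightharpoonup u$ in $L^2(J;H^1)$. Put $w=A\cos x+B\cos y$.

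For smooth $\zeta$ which is odd in each variable, the equation gives
\[
\ip\zeta{\{\psi,u_n\}}=\frac1R\frac d{ds}\ip\zeta f-\frac1\delta\ip\zeta{\mathbf c\cdot\nabla f}-\frac1R\ip{\Delta_\delta\zeta}{u_n}.
\]
By hypothesis, $R^{-1}=\kappa\nu\e^{s/\delta}\to0$ uniformly on $J$. Also $\frac d{ds}R^{-1}=R^{-1}/\delta$. By \eqref{un}, the right side therefore tends to zero as a distribution in $s$. Since $\nabla\psi\to\nabla w$ in $L^\infty(J;L^2)$, we find $\ip\zeta{\{w,u\}}=0$ for almost every $s$.

Replace $u$ by its part which is even in both variables. This does not affect any of the pairings used here. Then $\{w,u\}=0$ on $(0,\pi)^2$. On this square $\nabla w\ne0$, and the level sets of $w$ are connected. Hence $u$ is a function of $w$, and $\nabla u=k(w)\nabla w$ for some $k=k(s,h)$.

The projection of $g$ on $\E$ is $\frac\delta{1+\delta}A_n\cos x$. So $\ip u{\cos x}=2\pi^2A$ and $\ip u{\cos y}=0$. By \eqref{coarea}, this means
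\begin{equation}\label{constr}
\int k\,\Gamma_1\,dh=2\pi^2A^2,\qquad\int k\,\Gamma_2\,dh=0 .
\end{equation}
If $A=B$, then $\Gamma_1=\Gamma_2$ and \eqref{constr} is impossible. So the monotone function $Q$ equals $\frac12$ at one time at most.

Passing to the limit in \eqref{cas2} gives, for smooth $G$ with $G''$ bounded,
\[
\frac d{ds}\int G(w)=-\int G''k\,\Gamma_0\,dh .
\]
The quadratic and quartic choices of $G$ show that $A$ and $B$ are locally absolutely continuous where $A\ne B$. There the left side equals $\int G''(\frac{A'}A\Gamma_1+\frac{B'}B\Gamma_2)\,dh$. As $G$ is arbitrary,
\[
-k=\frac{A'}AX+\frac{B'}B(1-X)\qquad\text{for almost every }s .
\]
Now \eqref{constr} says that $\mathbb E(kX)=\mathbb Ek=Q$. Computing the covariance of $k$ and $X$ in two ways, we obtain
\[
Q(1-Q)=\Big(\frac{B'}B-\frac{A'}A\Big)\mathcal V(Q)=-\frac{Q'\,\mathcal V(Q)}{2Q(1-Q)} .
\]
That is, $\frac d{ds}\mathcal T(Q)=-1$. By continuity this holds across $Q=\frac12$ as well. Once $Q$ reaches $0$ it stays there, by monotonicity. This proves \eqref{ode}. In the last case of the theorem the limit is uniquely determined, so the whole sequence converges. \qed

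\appendix
\section{The pendulum lemma}\label{app}

\begin{proof}[Proof of Lemma \ref{Lpend}]
(i) We have
\[
(\Gamma,M)=2\sqrt2\int_{\T_{2\pi}}(1,\cos x)\,(\cos x-\sigma)_+^{1/2}\,dx .
\]
For $|\sigma|<1$, put $l=(1-\sigma)/2$ and substitute $\sin\frac x2=\sqrt l\sin v$. This gives
\[
-(\Gamma',M')=4\int_0^{\pi/2}\frac{(1,\,1-2l\sin^2v)}{\sqrt{1-l\sin^2v}}\,dv .
\]
So $\Gamma$ and $M$ are smooth up to $\sigma=1$, where they vanish with equal nonzero slopes. For $\sigma<-1$ we differentiate under the integral directly. With $\ell(\sigma)=\log(2+|\sigma+1|^{-1})$, we obtain on $[-2,1]$
\[
|\Gamma'|+|M'|+|\mu'|\lesssim\ell,\qquad|\Gamma''|+|M''|+|\mu''|\lesssim|\sigma+1|^{-1}.
\]
The bound on $\Gamma'$ gives the measure estimate. For $\sigma\le-2$, expanding $(1+\cos x/|\sigma|)^{1/2}$ in powers of $1/|\sigma|$ gives the asymptotics of $\mu$. As in \eqref{coarea}, $\int k(W)\sin^2x\,dxdY=\int kM\,d\sigma$. This shows that $M>0$, and with $k=\mu$ it gives the formula for $\K$. The integral converges because $M^2/\Gamma=O(|\sigma|^{-3/2})$.

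(ii) The operator $\{W,\cdot\}=Y\pa_x-\sin x\,\pa_Y$ generates the pendulum flow. For $\sigma\ne\pm1$, the time integrals of $1$, $Y^2$ and $\cos x$ over the level set $\{W=\sigma\}$ are $-\Gamma'$, $\Gamma$ and $-M'$. So the time integral of $S$ is
\[
\mu'\Gamma+\mu\Gamma'-M'=(\mu\Gamma-M)'=0 .
\]
The line $\{x=0\}$ meets this level set transversally at $Y=\pm\sqrt{2(1-\sigma)}$. It cuts the level set into two arcs which are exchanged by a reflection. As $S$ is even in both variables, its integral over each arc vanishes.

Hence $\{W,\zeta\}=S$ has a unique solution on $\{W\ne\pm1\}$ which vanishes on $\{x=0\}$, and this solution is smooth there. The reflections in $x$ and in $Y$ reverse the flow and preserve $S$. So $\zeta$ is odd in each variable.

On $\{W\ge-2\}$, the travel time from $\{x=0\}$ is $O(\ell(W))$, and $|S|\lesssim\ell(W)$. So $|\zeta|\lesssim\ell(W)^2$. Over this time, the differential of the flow is at most $\e^{C\ell(W)}\lesssim|W+1|^{-C}$. The crossing speed at $x=0$ is $\sqrt{2(1-W)}$, and $|\nabla S|\lesssim|W+1|^{-1}$. Differentiating the integral that defines $\zeta$ gives $|\nabla\zeta|\lesssim|W^2-1|^{-C}$.

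On $\{W\le-2\}$, which contains $\{|Y|\ge3\}$, we use $x$ as the parameter along the orbit. For $|x|\le\pi$,
\[
\zeta(x,Y)=\int_0^x\frac{S(x',Y')}{Y'}\,dx',\qquad Y'=Y\Big(1+\frac{2\cos x'-2\cos x}{Y^2}\Big)^{1/2}.
\]
By (i), $S=\cos x'+O(Y^{-2})$, and this may be differentiated. Therefore $\zeta=Y^{-1}\sin x+O(|Y|^{-3})$ and $|\nabla\zeta|\lesssim|Y|^{-1}$.

These bounds give $\zeta\in L^2$ and the estimate for $\nabla\zeta^\eta$. Finally $\{W,\theta_\eta(W)\}=0$, and
\[
\|\zeta-\zeta^\eta\|^2\lesssim\int_{\{\theta_\eta\ne1\}}\ell^4\,|\Gamma'|\,d\sigma\lesssim\eta|\log\eta|^5\lesssim\eta^{2/3}.\qedhere
\]
\end{proof}

\end{document}
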